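\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\act}{\curvearrowright}
\newcommand{\tensor}{\mathbin{\bar\otimes}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Rok}{h^{\mathrm{Rok}}}
\newcommand{\Sh}{\mathrm{Sh}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}
\title{Entropy and the position of the group algebra\\ in a crossed product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Neshveyev and St\o rmer conjectured that the entropy of an action of an abelian group is a conjugacy invariant of the masa which the group generates in the crossed product. We prove this with no commutativity, amenability or mixing hypothesis: for all free ergodic probability measure preserving actions of all countably infinite groups, Rokhlin entropy is an invariant of the inclusion $L(G)\subset L^\infty(X)\rtimes G$. When the entropy is positive, the inclusion determines the Cartan subalgebra $L^\infty(X)$ up to unitary conjugacy. It then determines the group and the action as soon as the group is icc or the action is weakly mixing. This answers the extended Neshveyev--St\o rmer question of Chifan and Das for all actions of positive entropy. We end with examples in which the inclusion determines neither the group nor the action.
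\end{abstract}

\section{Introduction}

In~\cite{NS}, Neshveyev and St\o rmer asked how much of a free ergodic action $G\act X$ of an abelian group is retained by the masa $L(G)$ of the hyperfinite factor $L^\infty(X)\rtimes G$. They showed that a weakly mixing action can be recovered from this masa together with the unitary conjugacy class of $L^\infty(X)$, and conjectured that the masa alone suffices. They also stated a weaker conjecture, that the masa determines the entropy of the action \cite[Section~5]{NS}.

Both problems make sense for nonabelian groups. Popa~\cite[Theorem~0.7]{Po3} recovered the action from the inclusion $L(G)\subset L^\infty(X)\rtimes G$ for clustering actions, a class which contains the Bernoulli shifts. Chifan and Das~\cite[Question~1.1]{CD} asked for which free ergodic actions of icc groups such a recovery is possible, and obtained it for nontrivial mixing extensions of free distal actions. These theorems prescribe the mixing behaviour of the whole action, either absolutely or relative to its distal factor. An action of positive entropy need not be of either kind. It has a Bernoulli factor, but nothing can be assumed about the extension above that factor.

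In this paper we show that a Bernoulli factor is enough. Throughout, groups are countably infinite, and actions are free, ergodic and measure preserving on standard probability spaces. We say that $G\act X$ and $H\act Y$ have \emph{isomorphic inclusions} if there is a $*$-isomorphism
\begin{equation}\label{E:theta}
\theta:L^\infty(X)\rtimes G\to L^\infty(Y)\rtimes H\quad\text{with}\quad\theta(L(G))=L(H).
\end{equation}
The canonical unitaries of the two crossed products are written $u_g$ and $v_h$, and $\Rok$ denotes Rokhlin entropy.

\begin{Theorem}\label{T:entropy}
If $G\act X$ and $H\act Y$ have isomorphic inclusions, then
\[\Rok(G\act X)=\Rok(H\act Y).\]
\end{Theorem}

For amenable groups $\Rok$ is the Kolmogorov--Sinai entropy, so Theorem~\ref{T:entropy} contains the entropy conjecture of~\cite{NS}. It holds even in cases where the inclusion does not determine the group. It is deduced from the following result.

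\begin{Theorem}\label{T:rigidity}
Let $\theta$ be as in \eqref{E:theta}, and suppose that one of the two actions has positive Rokhlin entropy.
\begin{enumerate}
\item $\theta(L^\infty(X))$ is unitarily conjugate to $L^\infty(Y)$.
\item The actions are orbit equivalent over an isometric factor, in the sense of Definition~{\rm\ref{D:isometric}}.
\item If $G$ is icc, then the actions are conjugate with respect to an isomorphism of $G$ onto $H$.
\item If one of the actions is weakly mixing, then there are a unitary $a\in L(H)$, an isomorphism $\delta:G\to H$ and a character $\chi$ of $G$ such that
\[a\theta(L^\infty(X))a^*=L^\infty(Y),\qquad a\theta(u_g)a^*=\chi(g)v_{\delta(g)}\quad(g\in G).\]
In particular, the actions are conjugate.
\end{enumerate}
\end{Theorem}

Statement~3 answers the question of Chifan and Das for every action of positive entropy. They also single out the case of mixing actions. We do not settle that case when the entropy is zero.

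Our method is related to the work of Cameron, Fang and Mukherjee~\cite{CFM} on mixing subalgebras, which builds on~\cite{JS}. They regard weakly null sequences of unitaries in a subalgebra $A$ as elements of an ultrapower. They also show that an asymptotic homomorphism identity for $\E_A$ along such a sequence is the exact opposite of the existence of finitely generated modules. We also work with such sequences, and a similar opposition appears here for bimodules. A Bernoulli factor of $H\act Y$ supplies a two-sided asymptotic homomorphism identity, and the commutativity of $L^\infty(X)$ supplies a singly generated module. The idea of conjugating an element by a sequence $u_{g_n}$ and exploiting the commutation that results is due to Popa~\cite{Po3}; see also~\cite{Io}. Here we have no control over commutators outside the Bernoulli factor, and a comparison of dimensions takes the place of the clustering estimates.

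The remaining sections are arranged as follows.

Section~\ref{S:Bernoulli} concerns a single crossed product with a Bernoulli factor. We split a vector $(a_nzb_n)$ of the ultrapower, with $a_n,b_n$ weakly null unitaries of the group algebra, into two parts, and describe the bimodule that each part generates. In Section~\ref{S:Cartan} we compare these bimodules with the one generated by a vector which commutes with a second Cartan subalgebra, and conclude that the two Cartan subalgebras are conjugate.

Section~\ref{S:orbit} shows that the resulting orbit equivalence can be arranged to have cocycles which depend only on an isometric factor. In Section~\ref{S:entropy} we check that such an orbit equivalence preserves entropy, and prove the two theorems. Section~\ref{S:examples} contains applications, and examples which show that the hypotheses of Theorem~\ref{T:rigidity} are needed.

We now fix notation and state the results that will be quoted. We write
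\[C=L^\infty(Y,\nu),\qquad M=C\rtimes H,\qquad A=L(H),\]
and $\sigma_h(c)=v_hcv_h^*=c(h^{-1}\,\cdot\,)$ for $c\in C$. The trace is $\tau$, and $\E_Q$ is the trace preserving expectation onto a subalgebra $Q$. For $a\in A$ put $\hat a(h)=\tau(av_h^*)$. The ultrapower along a fixed free ultrafilter $\omega$ is $M^\omega$.

The Rokhlin entropy of an ergodic action is the infimum of the Shannon entropies $\Sh(\alpha)$ of its countable generating partitions~\cite{Se1}. For free actions of amenable groups it agrees with Kolmogorov--Sinai entropy~\cite{ST}. We use three further facts.

\begin{itemize}
\item[(F1)] (Seward~\cite{Se2}.) A free ergodic action with positive Rokhlin entropy factors onto a Bernoulli shift whose base is not a point mass.
\item[(F2)] (Popa~\cite[Theorem~A.1]{Po1}, \cite[Theorem~2.1 and Corollary~2.3]{Po2}.) If two Cartan subalgebras $B,C$ of a separable ${\rm II}_1$ factor $M$ are not unitarily conjugate, then there are unitaries $w_m\in B$ with $\|\E_C(xw_my)\|_2\to0$ for all $x,y\in M$.
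\item[(F3)] (Chifan and Das~\cite{CD}.) Let $G$ and $H$ be icc and let $\theta$ be as in \eqref{E:theta}. If $\theta(L^\infty(X))$ is unitarily conjugate to $L^\infty(Y)$, then the actions are conjugate.
\end{itemize}

Fact (F3) is used only for statement~3 of Theorem~\ref{T:rigidity}.

\section{Weakly null unitaries and Bernoulli factors}\label{S:Bernoulli}

In this section $H\act Y$ has a nontrivial Bernoulli factor. Thus $C$ contains independent subalgebras $D_h\neq\mathbb C1$, $h\in H$, with $\sigma_l(D_h)=D_{lh}$. Let $D_F$ be the von Neumann algebra generated by the $D_h$ with $h\in F$, and let $D$ be the one generated by all of them. Then $N=D\rtimes H$ is a ${\rm II}_1$ factor and $A\subset N\subset M$.

Fix a self-adjoint $z\in D_e$ with $\tau(z)=0$ and $\tau(z^2)=1$, and put $z_h=\sigma_h(z)$. The elements
\[e_{h,j}=v_hzv_j^*=z_hv_{hj^{-1}}\qquad(h,j\in H)\]
are orthonormal. For $a,b\in A$ we have
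\begin{equation}\label{E:azb}
azb=\sum_{h,j}\hat a(h)\hat b(j^{-1})e_{h,j},\qquad \tau(zazb)=\tau(a)\tau(b).
\end{equation}

\begin{Lemma}\label{L:far}
Let $y=cv_l$ and $y'=c'v_{l'}$, where $c,c'\in D_F$ and $F$ is finite. There is a finite set $K\subset H$ such that
\[\langle ye_{h,j}y',e_{h',j'}\rangle=\langle \E_A(y)e_{h,j}\E_A(y'),e_{h',j'}\rangle\]
for all $h',j'\in H$, provided that none of $h$, $j$, $hj^{-1}$ lies in $K$.
\end{Lemma}

\begin{proof}
Take $K=l^{-1}F\cup F\cup l^{-1}FF^{-1}$ and put $k=hj^{-1}$. Then
\[ye_{h,j}y'=z_{lh}\,c\,\sigma_{lk}(c')v_{lkl'},\qquad
\E_A(y)e_{h,j}\E_A(y')=\tau(c)\tau(c')z_{lh}v_{lkl'}.\]
So it suffices to check that
\[\tau\big(z_{h'}z_{lh}\,c\,\sigma_{lk}(c')\big)=\tau(c)\tau(c')\tau(z_{h'}z_{lh}).\]
By the choice of $K$, the sets $\{lh\}$, $F$ and $lkF$ are pairwise disjoint. If $h'=lh$, both sides equal $\tau(c)\tau(c')$. If $h'\neq lh$, then $z_{lh}$ is independent of the other factors and both sides vanish.
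\end{proof}

Let $(a_n)$ and $(b_n)$ be sequences of unitaries in $A$ which converge weakly to $0$. Define
\begin{equation}\label{E:split}
\begin{aligned}
\xi&=(a_nzb_n)_n\in N^\omega,&
\zeta_k&=\big(\E_C(a_nzb_nv_k^*)\big)_n\in D^\omega,\\
\xi'&=\sum_{k\in H}\zeta_kv_k,&
\xi''&=\xi-\xi'.
\end{aligned}
\end{equation}
The vector $\xi'$ is the orthogonal projection of $\xi$ onto the closed span of the spaces $C^\omega v_k$, which is an $M$-$M$ subbimodule of $L^2(M^\omega)$. The first proposition shows that $\xi''$ generates a coarse $N$-$M$ bimodule.

\begin{Proposition}\label{P:coarse}
There is a contractive $N$-$M$ bimodule map
\[V:L^2(N)\otimes L^2(M)\to L^2(M^\omega)\quad\text{with}\quad V(1\otimes1)=\xi''.\]
\end{Proposition}

\begin{proof}
We first prove the asymptotic homomorphism identity
\begin{equation}\label{E:AH}
\langle y\xi''y',\xi''\rangle=\langle\E_A(y)\xi''\E_A(y'),\xi''\rangle\qquad(y\in N,\ y'\in M).
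\end{equation}
For a finite set $K\subset H$, let $\xi^K=\xi-\sum_{k\in K}\zeta_kv_k$. This element is represented by the sequence
\[\sum_{hj^{-1}\notin K}\hat a_n(h)\hat b_n(j^{-1})e_{h,j}.\]
The terms with $h\in K$ or $j\in K$ have total squared norm at most
\[\sum_{h\in K}|\hat a_n(h)|^2+\sum_{j\in K}|\hat b_n(j^{-1})|^2,\]
which tends to $0$. Hence, if $y,y'$ are as in Lemma~\ref{L:far} and $K$ is large enough, \eqref{E:AH} holds with $\xi^K$ in place of $\xi''$. Letting $K$ increase to $H$ gives \eqref{E:AH} for these $y,y'$. Both sides are normal in each variable, so \eqref{E:AH} holds for all $y,y'\in N$. Finally, $\xi''\in L^2(N^\omega)$, so replacing $y'\in M$ by $\E_N(y')$ changes neither side. This proves \eqref{E:AH}.

By \eqref{E:azb}, for $a,b\in A$,
\[\langle a\xi b,\xi\rangle=\lim_{n\to\omega}\tau\big(z(a_n^*aa_n)z(b_nbb_n^*)\big)=\tau(a)\tau(b).\]
The vector $\xi''$ is the image of $\xi$ under a bimodular projection. Therefore the positive functional $\psi(a\otimes b^\op)=\langle a\xi''b,\xi''\rangle$ is dominated by $\tau\otimes\tau$, and it extends to a normal functional $\psi\leq\tau\otimes\tau$ on $A\tensor A^\op$. If $S=\sum_i y_i\otimes(y_i')^\op$ is a finite sum with $y_i\in N$ and $y_i'\in M$, then \eqref{E:AH} gives
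\[\Big\|\sum_iy_i\xi''y_i'\Big\|_2^2=\psi\big(\E_{A\tensor A^\op}(S^*S)\big)\leq(\tau\otimes\tau)(S^*S).\]
So $V(y\otimes y')=y\xi''y'$ defines the required map.
\end{proof}

The second proposition shows that each $\zeta_k$ generates an $M$-$M$ bimodule which is mixing relative to $C$.

\begin{Proposition}\label{P:mixing}
For every $k\in H$ there is $\varphi\in\ell^1(H)$ such that
\[|\langle y\zeta_ky',\zeta_k\rangle|\leq\|y'\|_2\sum_{l\in H}|\varphi(l)|\,\|\E_C(yv_l^*)\|_2\qquad(y,y'\in M).\]
\end{Proposition}

\begin{proof}
By \eqref{E:azb}, $\zeta_k$ is represented by
\[x_n=\sum_ht_n(h)z_h,\qquad t_n(h)=\hat a_n(h)\hat b_n(h^{-1}k).\]
We have $\sum_h|t_n(h)|\leq1$ by the Cauchy--Schwarz inequality, and $t_n\to0$ pointwise. Put
\[\varphi(l)=\lim_{n\to\omega}\tau(x_n^*\sigma_l(x_n))=\lim_{n\to\omega}\sum_ht_n(h)\overline{t_n(lh)}.\]
Then $\sum_l|\varphi(l)|\leq1$. We claim that
\begin{equation}\label{E:indep}
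\lim_{n\to\omega}\tau\big(f\,x_n^*\sigma_l(x_n)\big)=\tau(f)\varphi(l)\qquad(f\in C).
\end{equation}
The elements $x_n^*\sigma_l(x_n)$ lie in $D$ and are uniformly bounded. We may therefore replace $f$ by $\E_D(f)$, and then assume that $f\in D_F$ with $F$ finite. Deleting from $x_n$ the terms with $h\in F\cup l^{-1}F$ changes it by an amount which tends to $0$ in norm. After this deletion, $x_n^*\sigma_l(x_n)$ is independent of $f$. This proves \eqref{E:indep}.

For $c,c'\in C$, it follows that
\[\langle cv_l\zeta_kc'v_{l'},\zeta_k\rangle=\delta_{ll',e}\,\varphi(l)\,\tau(c\sigma_l(c'))=\varphi(l)\tau(cv_lc'v_{l'}).\]
By normality,
\[\langle y\zeta_ky',\zeta_k\rangle=\sum_l\varphi(l)\,\tau\big(\E_C(yv_l^*)v_ly'\big)\qquad(y,y'\in M),\]
and the inequality follows.
\end{proof}

\section{Conjugacy of Cartan subalgebras}\label{S:Cartan}

We now suppose that $M$ has a second decomposition $M=B\rtimes G$, with $B=L^\infty(X)$. In this section, one of the group algebras need only be contained in the other.

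\begin{Theorem}\label{T:Cartan}
Let $M=B\rtimes G=C\rtimes H$ with $L(G)\subset L(H)$. If $H\act Y$ has a nontrivial Bernoulli factor, then $B$ and $C$ are unitarily conjugate in $M$.
\end{Theorem}

We keep the notation of Section~\ref{S:Bernoulli}. The proof needs one lemma, which is where the commutativity of $B$ will be used.

\begin{Lemma}\label{L:dimension}
Suppose that $\eta\in L^2(M^\omega)$ satisfies $b\eta=\eta b$ for all $b\in B$. Then $\eta$ is orthogonal to the range of every bounded $N$-$M$ bimodule map $V:L^2(N)\otimes L^2(M)\to L^2(M^\omega)$.
\end{Lemma}

\begin{proof}
For $g\in G$ and $b\in B$ we have $u_gb\eta=u_g\eta b\in A\eta M$. So $M\eta M$ and $A\eta M$ have the same closed span $\mathcal K$. Put
\[P=N\tensor M^\op,\qquad Q=A\tensor M^\op,\]
and identify the bimodule $L^2(N)\otimes L^2(M)$ with the left $P$-module $L^2(P)$. The map $V^*$ is also $N$-$M$ bimodular. Hence the closure $\mathcal L$ of $V^*\mathcal K$ is a $P$-submodule of $L^2(P)$, and it is generated as a $Q$-module by the single vector $V^*\eta$. In particular, $\dim_Q\mathcal L\leq1$.

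Suppose that $\mathcal L\neq0$. Since $P$ is a ${\rm II}_1$ factor, $L^2(P)$ embeds as a $P$-module into a finite direct sum of copies of $\mathcal L$. Thus $\dim_QL^2(P)<\infty$. This is impossible, because the vectors $z_h\otimes1$, $h\in H$, generate pairwise orthogonal copies of $L^2(Q)$. Therefore $V^*\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Cartan}]
Since $z\neq0$, there is $g_0\in G$ such that $b=\E_B(zu_{g_0})\neq0$. Take a sequence $(g_n)$ of distinct elements of $G$. The unitaries $a_n=u_{g_n}$ and $b_n=u_{g_0}u_{g_n}^*$ belong to $A$ and converge weakly to $0$. Define $\xi,\zeta_k,\xi',\xi''$ by \eqref{E:split}, and let
\[\eta=(u_{g_n}bu_{g_n}^*)_n\in B^\omega.\]
Then $\eta$ commutes with $B$, and
\[\langle\xi,\eta\rangle=\tau(b^*zu_{g_0})=\|b\|_2^2>0.\]
By Proposition~\ref{P:coarse} and Lemma~\ref{L:dimension}, $\langle\xi'',\eta\rangle=0$. Hence $\langle\zeta_kv_k,\eta\rangle\neq0$ for some $k$. Let $\eta_0$ be the projection of $\eta$ onto the closed span of $M\zeta_kM$. This projection is bimodular, so $\eta_0$ is a nonzero vector which commutes with $B$.

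Assume that $B$ and $C$ are not unitarily conjugate, and choose unitaries $w_m\in B$ as in (F2). For $x_1,x_2,y_1,y_2\in M$, Proposition~\ref{P:mixing} gives
\[|\langle w_m\,x_1\zeta_ky_1\,w_m^*,\,x_2\zeta_ky_2\rangle|\leq\|y_1\|\|y_2\|\sum_l|\varphi(l)|\,\|\E_C(x_2^*w_mx_1v_l^*)\|_2.\]
The right side tends to $0$ by dominated convergence. By density, $\langle w_m\eta_0w_m^*,\eta_0\rangle\to0$. But $w_m\eta_0w_m^*=\eta_0\neq0$, a contradiction.
\end{proof}

\section{Orbit equivalence over an isometric factor}\label{S:orbit}

Conjugacy of the Cartan subalgebras gives an orbit equivalence, and orbit equivalence alone does not preserve entropy. In this section we extract the extra information carried by the equality $L(G)=L(H)$. No Bernoulli factor is needed here.

\begin{Definition}\label{D:isometric}
An invariant $\sigma$-algebra of an action is an \emph{isometric factor} if it is generated by an equivariant map into a separable metric space on which the group acts by isometries.

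Actions of $G$ and $H$ are \emph{orbit equivalent over an isometric factor} if they have isomorphic copies on one probability space $\Omega$ with the following properties. The copies have the same orbits, and there is a $\sigma$-algebra $\ZZ$ which is an isometric factor for both and contains all the sets
\[\Omega_{g,h}=\{s\in\Omega:g\cdot s=h\cdot s\}\qquad(g\in G,\ h\in H).\]
\end{Definition}

\begin{Theorem}\label{T:orbit}
Let $M=B\rtimes G=C\rtimes H$ with $L(G)=L(H)=A$, and suppose that $uBu^*=C$ for a unitary $u\in M$.
\begin{enumerate}
\item The two actions are orbit equivalent over an isometric factor.
\item If one of them is weakly mixing, then there are $a\in\U(A)$, an isomorphism $\delta:G\to H$ and a character $\chi$ of $G$ such that $aBa^*=C$ and $au_ga^*=\chi(g)v_{\delta(g)}$ for all $g\in G$.
\end{enumerate}
\end{Theorem}

Statement~2 is not new in substance. It goes back to~\cite{NS} for abelian groups, and was generalized in~\cite[Theorem~5.2]{Po3} and~\cite{Va}. We include it because it follows quickly from the construction used for statement~1.

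The unitaries $uu_gu^*$ normalize $C$, and so define an action $(g,y)\mapsto g\cdot y$ of $G$ on $Y$ which is isomorphic to $G\act X$. It has the same orbits as the action of $H$~\cite{Si}. Write $g\cdot y=w(g,y)y$ with $w(g,y)\in H$. For almost every $y$, the map $g\mapsto w(g,y)$ is a bijection of $G$ onto $H$.

To $x=\sum_hx_hv_h\in M$, with $x_h\in C$, associate the function
\[\tilde x:Y\to L^2(A),\qquad \tilde x(y)=\sum_hx_h(y)v_h.\]
This identifies $L^2(M)$ with $L^2(Y;L^2(A))$. For $c\in C$ and $a\in A$,
\begin{equation}\label{E:symbol}
(cv_hxa)^\sim(y)=c(y)\,v_h\,\tilde x(h^{-1}y)\,a.
\end{equation}

\begin{Lemma}\label{L:unitary}
Let $U=\tilde u$. For almost every $y$, $U(y)$ is a unitary in $A$, and
\begin{equation}\label{E:U}
U(g\cdot y)\in\T\,v_{w(g,y)}U(y)u_g^*\qquad(g\in G).
\end{equation}
\end{Lemma}

\begin{proof}
Let $c\in C$ and $a\in A$. Since $u^*cu\in B$ and $a\in L(G)$, we have
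\[\int_Yc(y)\,\tau\big(U(y)^*U(y)a\big)\,d\nu(y)=\tau(u^*cu\,a)=\tau(c)\tau(a).\]
Letting $a$ run through the $v_h$, we get $U(y)^*U(y)=1$ almost everywhere. As $A$ is finite, $U(y)$ is a unitary.

The $h$-th Fourier coefficient of $uu_gu^*$ has modulus one on the set $\{y:g^{-1}\cdot y=h^{-1}y\}$ and vanishes elsewhere. Apply \eqref{E:symbol} to the identity $(uu_gu^*)u=uu_g$ and evaluate at $g\cdot y$. This gives $\lambda v_{w(g,y)}U(y)=U(g\cdot y)u_g$ for some $\lambda\in\T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:orbit}]
Let $\PP=\U(A)/\T$, with the complete separable metric $d([a],[b])=\min_{\lambda\in\T}\|a-\lambda b\|_2$. The group $G\times H$ acts on $\PP$ by the isometries $(g,h)[a]=[v_hau_g^*]$. Each of $G$ and $H$ acts freely, with distinct points of an orbit at distance $\sqrt2$. Consequently $\PP/G$ and $\PP/H$ are separable metric spaces, and the quotient maps are local isometries. Also, there are Borel fundamental domains $F_G,F_H\subset\PP$ for the two groups.

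1. Give $\Sigma=H\times Y$ the product of counting measure and $\nu$. Define commuting measure preserving actions on it by
\[h(k,y)=(hk,y),\qquad g(k,y)=(kw(g,y)^{-1},g\cdot y).\]
The set $\{e\}\times Y$ is a fundamental domain for each group. The induced actions $G\act\Sigma/H$ and $H\act\Sigma/G$ are isomorphic to $G\act X$ and $H\act Y$. In particular, $G\times H$ acts ergodically on $\Sigma$. By \eqref{E:U}, the map
\[\Psi:\Sigma\to\PP,\qquad\Psi(k,y)=[v_kU(y)],\]
is $G\times H$-equivariant. Let $m$ be the image under $\Psi$ of the measure on $\Sigma$. The preimages of $F_G$ and $F_H$ are fundamental domains in $\Sigma$, so $m(F_G)=m(F_H)=1$. Thus $m$ is $\sigma$-finite, invariant and ergodic.

We now choose a common fundamental domain in $\PP$, by the standard argument from measure equivalence (see~\cite{Fu}). By ergodicity and exhaustion, there are sets $E_i$ and elements $(g_i,h_i)$ such that, modulo $m$-null sets,
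\[F_H=\bigsqcup_iE_i,\qquad F_G=\bigsqcup_i(g_i,h_i)E_i.\]
Then $F=\bigsqcup_ih_iE_i$ is a fundamental domain for both groups in $(\PP,m)$, and $\Omega=\Psi^{-1}(F)$ is one for both groups in $\Sigma$.

Identifying $\Omega$ with $\Sigma/H$ and with $\Sigma/G$ produces copies of the two actions on $\Omega$. For both, the orbits are the intersections of $\Omega$ with the $G\times H$-orbits. For $s\in\Omega$, we have $g\cdot s=h\cdot s$ exactly when $(g,h)s\in\Omega$, that is, when $(g,h)\Psi(s)\in F$. So every $\Omega_{g,h}$ belongs to the $\sigma$-algebra $\ZZ$ generated by $\Psi|_\Omega$. Since $F$ is a fundamental domain for both groups, $\ZZ$ is also generated by the $G$-equivariant map $\Omega\to\PP/H$, and by the $H$-equivariant map $\Omega\to\PP/G$. Hence it is an isometric factor for both actions.

2. The hypotheses and the conclusion are symmetric in the two decompositions, so assume that $G\act X$ is weakly mixing. Let $\Theta(y)$ be the class of $U(y)$ in $\PP/H$. By \eqref{E:U}, the function $d(\Theta(y),\Theta(y'))$ is invariant under the diagonal action of $G$. It is therefore almost everywhere constant, and by separability the constant is $0$. So there is $a\in\U(A)$ such that
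\[U(y)=\lambda(y)v_{k(y)}a\]
almost everywhere, with measurable $\lambda:Y\to\T$ and $k:Y\to H$. Let $p_h$ be the indicator function of $\{y:k(y)=h\}$. The unitary $u_0=ua^*$ equals $\sum_h\lambda p_hv_h$, and hence
\[u_0c=\Big(\sum_hp_h\sigma_h(c)\Big)u_0\qquad(c\in C).\]
Thus $u_0$ normalizes the masa $C$, and $aBa^*=u_0^*Cu_0=C$. Substituting the formula for $U$ in \eqref{E:U} shows that $au_ga^*=\chi(g)v_{\delta(g)}$ for some $\chi(g)\in\T$ and $\delta(g)\in H$. Both $\chi$ and $\delta$ are homomorphisms. Finally, $\delta$ is bijective, because the $au_ga^*$ form an orthonormal basis of $L^2(A)$.
\end{proof}

\section{Entropy}\label{S:entropy}

Rudolph and Weiss~\cite{RW} showed that an orbit equivalence of amenable group actions preserves the entropy relative to a factor which carries its cocycles. Seward~\cite{Se1} uses the same principle for Rokhlin entropy. The case that we need has a short direct proof.

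\begin{Lemma}\label{L:isometric}
Let $\ZZ$ be an isometric factor of $G\act(\Omega,\mu)$. Then $\Rok(G\act\Omega)$ is the infimum of $\Sh(\alpha)$ over the countable partitions $\alpha$ whose translates, together with $\ZZ$, generate all measurable sets.
\end{Lemma}

\begin{proof}
The infimum is clearly at most $\Rok(G\act\Omega)$. For the converse, let $\varepsilon>0$. It suffices to find a countable partition $\beta$ with $\Sh(\beta)<\varepsilon$ whose translates generate a $\sigma$-algebra containing $\ZZ$. Then $\alpha\vee\beta$ is generating for each $\alpha$ as in the statement, and $\Sh(\alpha\vee\beta)\leq\Sh(\alpha)+\varepsilon$.

Let $\Theta:\Omega\to Z$ be an equivariant map which generates $\ZZ$, as in Definition~\ref{D:isometric}. Fix $t$ in the support of $\Theta_*\mu$. Since $\mu$ has no atoms, for each $j\geq1$ there is a set
\[E_j\subset\{s:d(\Theta(s),t)<1/j\}\]
with $0<\mu(E_j)<2^{-j}$ and $\Sh(\{E_j,\Omega\setminus E_j\})<2^{-j}\varepsilon$. Almost every point lies in finitely many $E_j$. So the join $\beta$ of these two-set partitions is countable modulo null sets, and $\Sh(\beta)<\varepsilon$.

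Enumerate $G$. By ergodicity, almost every $s$ lies in some translate $gE_j$. Put $\Theta_j(s)=gt$ for the first such $g$. Then $\Theta_j$ is measurable with respect to the translates of $\beta$, and $d(\Theta_j(s),\Theta(s))<1/j$. So $\Theta$ is measurable with respect to these translates as well.
\end{proof}

\begin{Proposition}\label{P:entropy}
Two actions which are orbit equivalent over an isometric factor have the same Rokhlin entropy.
\end{Proposition}

\begin{proof}
Use the notation of Definition~\ref{D:isometric}. For a measurable set $S$,
\[h\cdot S=\bigcup_{g\in G}g\cdot(S\cap\Omega_{g,h}),\qquad g\cdot S=\bigcup_{h\in H}h\cdot(S\cap\Omega_{g,h}).\]
So a $\sigma$-algebra containing $\ZZ$ is $G$-invariant if and only if it is $H$-invariant. Hence the infimum in Lemma~\ref{L:isometric} is taken over the same partitions for the two actions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rigidity}]
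Identify the two crossed products by means of $\theta$. By (F1), one of the actions has a nontrivial Bernoulli factor. Theorem~\ref{T:Cartan}, with the roles of the actions exchanged if necessary, gives statement~1. Statements~2 and~4 then follow from Theorem~\ref{T:orbit}. If $G$ is icc, then $L(H)=L(G)$ is a factor, so $H$ is icc too, and statement~3 follows from statement~1 and (F3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:entropy}]
If both entropies vanish, there is nothing to prove. Otherwise, apply statement~2 of Theorem~\ref{T:rigidity} and Proposition~\ref{P:entropy}.
\end{proof}

\section{Further results and examples}\label{S:examples}

\subsection{Subalgebras of the hyperfinite factor}

For amenable groups the crossed product is always the hyperfinite ${\rm II}_1$ factor $R$, so the ambient algebra carries no information about the action. Theorems~\ref{T:entropy} and~\ref{T:rigidity} have the following immediate consequences.

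\begin{Corollary}
If two ergodic actions of abelian groups give conjugate masas of $R$, then they have the same Kolmogorov--Sinai entropy.
\end{Corollary}

\begin{Corollary}
Let $G\act X$ be an action of positive entropy of an amenable icc group, and let $H\act Y$ be any action of an amenable group. The inclusions $L(G)\subset R$ and $L(H)\subset R$ are isomorphic if and only if the actions are conjugate with respect to an isomorphism of $G$ onto $H$.
\end{Corollary}

Neshveyev and St\o rmer also conjectured that every automorphism of the crossed product which preserves the group masa carries $L^\infty(X)$ to a unitary conjugate of itself. Statement~1 of Theorem~\ref{T:rigidity} proves this in positive entropy, and for arbitrary groups.

\subsection{Inclusions which do not determine the action}

Let $K_1=\Z/4\Z$ and $K_2=\Z/2\Z\times\Z/2\Z$, each acting on itself by translation. For both groups, $L(K_i)\subset\ell^\infty(K_i)\rtimes K_i$ is isomorphic to the inclusion of the diagonal matrices $\mathbb C^4$ in $M_4(\mathbb C)$.

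\begin{Example}
Let $\Z\act X$ be a Bernoulli shift. The product actions $\Z\times K_i\act X\times K_i$ are free and ergodic, and have positive entropy. Their inclusions are isomorphic, since both are the tensor product of $L(\Z)\subset L^\infty(X)\rtimes\Z$ with $\mathbb C^4\subset M_4(\mathbb C)$. The groups are not isomorphic. So the additional hypotheses in statements~3 and~4 of Theorem~\ref{T:rigidity} cannot be omitted, and Theorem~\ref{T:entropy} is not merely a consequence of conjugacy.
\end{Example}

\begin{Example}
Let the wreath product $G_i=K_i\wr\Z$ act on $K_i^\Z$, with $\bigoplus_\Z K_i$ acting by translations and $\Z$ by the shift. An action of this form is used for a different purpose by Chifan and Flood~\cite[Section~4]{CF}. The groups $G_i$ are finitely generated, amenable and icc. The actions are free, and they are weakly mixing because the shift is. Both inclusions are isomorphic to
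\[\Big(\overline{\bigotimes}_\Z\,\mathbb C^4\Big)\rtimes\Z\ \subset\ \Big(\overline{\bigotimes}_\Z\,M_4(\mathbb C)\Big)\rtimes\Z.\]
However, $G_1$ has an element of order four and $G_2$ does not. So the assumption of positive entropy cannot be removed from Theorem~\ref{T:rigidity}, even for weakly mixing actions of icc groups.
\end{Example}

\end{document}
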